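# Openness and convexity for the scalar curvature momentum map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scalar curvature is a momentum map for the group of Hamiltonian diffeomorphisms. We prove a Kirwan convexity theorem for this map, in every Kähler class, and we determine its image. A smooth function is a value of the map at a point with no infinitesimal stabilizer if and only if its decreasing rearrangement lies in an explicit convex set. This set is cut out by one linear inequality for each geodesic ray or, in the projective case, for each test configuration. In particular, a Kähler class is semistable if and only if every nonconstant function with the correct mean is a scalar curvature.

## 1. Introduction

### The problem and previous results

For a compact group acting on a compact connected Hamiltonian manifold, the momentum image meets the Weyl chamber in a convex polytope [A, GS, Ki]. Birtea, Ortega and Ratiu [BOR] identified openness of the momentum map as the source of this convexity. They left open the problem of applying this idea in infinite dimensions, for instance to groups of symplectic diffeomorphisms, where no local normal form is available. The classical infinite-dimensional convexity theorems concern torus projections of orbits [AP, BFR, N], or loop group actions with proper momentum map [MW].

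We treat the Donaldson–Fujiki momentum map [D1, F]. Let $(X,J_0,\omega)$ be a compact connected Kähler manifold of complex dimension $n\ge1$, and put
$$m=\frac{\omega^n}{\int_X\omega^n},\qquad G=\operatorname{Ham}(X,\omega),\qquad \mathfrak g=\Big\{h\in C^\infty(X,\mathbb R):\int h\,dm=0\Big\}.$$
Let $\mathcal O$ be the set of $\omega$-compatible complex structures $\Phi^*J_0$, where $\Phi$ is a diffeomorphism isotopic to the identity. This is the "complexified orbit" of $J_0$. By Moser's theorem, the Kähler structures $(\omega,J)$ with $J\in\mathcal O$ are, up to isotopy, the Kähler metrics on $(X,J_0)$ in the class $[\omega]$. The momentum map is
$$\mu:\mathcal O\to\mathfrak g,\qquad \mu(J)=S(\omega,J)-\bar S,$$
where $S=\operatorname{tr}_\omega\operatorname{Ric}$ and $\bar S$ is its mean. The problem is to find $\mu(\mathcal O)$.

The best previous results each answer one question about this image.

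* **Does it contain $0$?** This is the Yau–Tian–Donaldson problem for constant scalar curvature Kähler (cscK) metrics. It was solved in terms of geodesic rays by Chen–Cheng [CC], with [BDL2]. Algebraic solutions are due to Boucksom–Jonsson [BJ], Darvas–Zhang [DZ] and Trusiani [T], building on Li [Li].
* **What is its $L^2$ distance from $0$?** Donaldson's conjectural formula [D3] was proved by Hisamoto [H2], following Xia [X]. See also [Cal].
* **Does it contain a function greater than $-\bar S$?** Classes with positive scalar curvature were characterized by Sha [S].

Nonconstant scalar curvature has been prescribed under torus symmetry, through Abreu's equation [D2, FS], and for almost-Kähler metrics up to a diffeomorphism that changes $\omega$ [KS].

### Results

For a function $v$ on a probability space, let $v^*$ be the nonincreasing function on $(0,1)$ with the same distribution. As in [BFR], $h^*$ plays the role of the ordered spectrum of $h\in\mathfrak g$. The Weyl chamber is
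$$\mathfrak t_+=\Big\{f\in L^\infty(0,1): f\text{ nonincreasing},\ \int_0^1 f=0\Big\}.$$
We write $\langle f,\lambda\rangle=\int_0^1f\lambda$.

Let $\mathcal R$ be the set of normalized finite-energy geodesic rays of Kähler potentials issuing from $0$ (see §2). For $\ell\in\mathcal R$, let $M^\infty(\ell)\in(-\infty,\infty]$ be the slope at infinity of the K-energy. Let $\lambda_\ell=(\dot\ell_0)^*$ be the rearranged initial velocity. Define
$$W_\ell(f)=M^\infty(\ell)+\langle f,\lambda_\ell\rangle,$$
$$P=\{f\in\mathfrak t_+:W_\ell(f)>0\ \ \forall \ell\in\mathcal R\},\qquad 
\overline P=\{f\in\mathfrak t_+:W_\ell(f)\ge0\ \ \forall \ell\in\mathcal R\}.$$
Both sets are convex.

Call $J\in\mathcal O$ *regular* if no nonzero Hamiltonian vector field preserves it. The regular points form a dense subset $\mathcal O^{\rm reg}$ (Lemma 7). Every point is regular if $X$ has no nonzero holomorphic vector field with a zero.

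**Theorem A (convexity).** *For every compact connected Kähler manifold,*
$$\mu(\mathcal O^{\rm reg})=\{h\in\mathfrak g:h^*\in P\},\qquad \mu(\mathcal O)\subset\{h\in\mathfrak g:h^*\in\overline P\}.$$
*In the uniform topology, $P$ is open in $\mathfrak t_+$ and has closure $\overline P$. The uniform closure of $\{\mu(J)^*:J\in\mathcal O\}$ is the convex set $\overline P\cap C[0,1]$.*

The first identity involves no closure. Whenever $h^*\in P$, the equation $S(\omega,J)=\bar S+h$ has a smooth integrable solution $J$. The case $h=0$ is the known cscK theorem.

Theorem A rests on the following two results. They take the place of the normal form and of the local-to-global principle in [BOR].

**Theorem B (weak openness).** *Let $J\in\mathcal O^{\rm reg}$. Let $h_j\in\mathfrak g$ be uniformly bounded and converge weakly in $L^2$ to $\mu(J)$. Then for large $j$ we have $h_j=\mu(J_j)$, where $J_j\in\mathcal O^{\rm reg}$ and $J_j\to J$ uniformly.*

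**Theorem C (separation).** *Let $K\subset\mathfrak g$ be nonempty, convex and $G$-invariant. Then at least one of the following holds:*

1. *$K$ meets $\mu(\mathcal O)$;*
2. *there is $\ell\in\mathcal R$ such that $W_\ell(k^*)\le0$ for all $k\in K$.*

*If $K$ is open in the uniform topology, exactly one holds.*

Call $[\omega]$ *semistable* if $M^\infty\ge0$ on $\mathcal R$.

**Corollary 1.** *The class $[\omega]$ is semistable if and only if $\mu(\mathcal O)\supset\mathfrak g\setminus\{0\}$. It contains a cscK metric if and only if $\mu$ is surjective.*

For example, on $\mathbb{CP}^n$ or on a Calabi–Yau manifold, every smooth function with mean $\bar S$ is the scalar curvature of an $\omega$-compatible complex structure isotopic to the given one.

Now suppose $\omega\in2\pi c_1(L)$ with $L$ ample. For a normal ample test configuration $\mathcal X$, let $\lambda_{\mathcal X}$ be the nonincreasing function on $(0,1)$ whose distribution is the Duistermaat–Heckman measure, translated to have barycentre $0$. Signs are as in [BHJ].

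**Corollary 2.** *A function $h\in\mathfrak g$ lies in $\mu(\mathcal O^{\rm reg})$ if and only if there is $\delta>0$ such that*
$$\operatorname{DF}(\mathcal X)+\langle h^*,\lambda_{\mathcal X}\rangle\ge\delta\|\lambda_{\mathcal X}\|_1\quad\text{for all }\mathcal X.$$
*Moreover, $(X,L)$ is K-semistable if and only if $\mu(\mathcal O)\supset\mathfrak g\setminus\{0\}$.*

The last two corollaries hold in any Kähler class. Put $\|\ell\|_q=\inf_{c\in\mathbb R}\|\lambda_\ell-c\|_q$.

**Corollary 3.** *For $1\le p\le\infty$ and $1/p+1/q=1$,*
$$\inf_{\mathcal O}\|\mu\|_{L^p(m)}=\sup\Big\{\frac{-M^\infty(\ell)}{\|\ell\|_q}:\ \ell\in\mathcal R,\ M^\infty(\ell)<0,\ \|\ell\|_q<\infty\Big\},$$
*where $\sup\emptyset=0$. The supremum is attained when it is positive.*

**Corollary 4.**

1. *Let $a<0<b$. The class contains a metric with $a<S-\bar S<b$ if and only if the element of $\mathfrak t_+$ taking only the values $b$ and $a$ lies in $P$.*
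2. *If $\bar S<0$, the class contains a metric with $S<0$ if and only if $M^\infty(\ell)+\bar S\inf\lambda_\ell>0$ for all $\ell\in\mathcal R$.*
3. *If $\bar S>0$, the class contains a metric with $S>0$ if and only if $M^\infty(\ell)+\bar S\sup\lambda_\ell>0$ for all $\ell\in\mathcal R$.*

To my knowledge, Theorem A for $h\neq0$, Theorem B, and Theorem C for general $K$ are new. The case $p=2$ of Corollary 3 is the geodesic-ray form of [H2, X], and Corollary 4(3) concerns the question treated in [S]. Only Corollary 2 depends on recent preprints. Connectedness of the fibres of $\mu$ is not addressed.

**Sources of the method.** Hisamoto [H2] applies Leray–Schauder theory to a twisted equation coupling scalar curvature to the terminal velocity of a geodesic. Section 5 uses this scheme with a different coupling: a bounded continuous selection from an arbitrary invariant convex set. Combining local solvability with approximation by diffeomorphisms goes back to Kazdan–Warner [KW]. Since our diffeomorphisms preserve volume, we need local solvability in the weak topology. Rearrangement-invariant functionals of geodesic velocities were studied by Lempert [L2].

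## 2. Notation and quoted results

Let $\mathcal H$ be the space of smooth $\varphi$ with $\omega_\varphi=\omega+i\partial\bar\partial\varphi>0$. Write $m_\varphi$, $S_\varphi$, $\operatorname{tr}_\varphi$ and $\Delta_\varphi=\operatorname{tr}_\varphi i\partial\bar\partial$ for the associated probability measure, scalar curvature, trace and Laplacian. If $J=\Phi^*J_0\in\mathcal O$, then $\Phi^*\omega_\varphi=\omega$ for some $\varphi\in\mathcal H$, and
$$\mu(J)=(S_\varphi-\bar S)\circ\Phi.$$
The sets $\mu(\mathcal O)$ and $\mu(\mathcal O^{\rm reg})$ are $G$-invariant.

For a closed real $(1,1)$-form $\eta$, let $\bar\eta$ be the mean of $\operatorname{tr}_\varphi\eta$. The functionals $E$, $M$ and $\mathcal J_\eta$ vanish at $0$ and have differentials
$$dE(v)=\int v\,dm_\varphi,\quad dM(v)=-\int v(S_\varphi-\bar S)\,dm_\varphi,\quad d\mathcal J_\eta(v)=\int v(\operatorname{tr}_\varphi\eta-\bar\eta)\,dm_\varphi .$$
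With $\operatorname{Ent}(\varphi)=\int\log(m_\varphi/m)\,dm_\varphi\ge0$, the Chen–Tian formula reads $M=\operatorname{Ent}-\mathcal J_{\operatorname{Ric}\omega}$.

We use the following facts.

**(F1) Finite-energy geodesics** [Da, BDL1]. Let $(\mathcal E^1,d_1)$ be Darvas's completion of $\mathcal H$. Each of its elements is a decreasing limit of elements of $\mathcal H$, and such sequences converge in $d_1$. Any two points are joined by a *geodesic* $u_t$, defined as the upper envelope of subgeodesics. It is convex in $t$, has constant $d_1$-speed, and restricts to geodesics on subintervals. It depends monotonically and $d_1$-continuously on its endpoints, and commutes with decreasing limits of endpoints. The functional $E$ is continuous, and is affine along geodesics. For $\varphi,\psi\in\mathcal H$,
$$E(\psi)-E(\varphi)\le\int(\psi-\varphi)\,dm_\varphi,\qquad \int|\psi-\varphi|\,dm_\varphi\le C\,d_1(\varphi,\psi).$$

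**(F2) Smooth endpoints** [C, Be, Da]. If $u_0,u_1\in\mathcal H$, the geodesic is $C^1$ on $[0,1]\times X$. The distribution of $\dot u_0$ under $m_{u_0}$ equals that of $\dot u_1$ under $m_{u_1}$. Its mean is $E(u_1)-E(u_0)$, and its first absolute moment is $d_1(u_0,u_1)$.

**(F3) The K-energy** [BB, BDL1, BBEGZ]. The functional $M$ extends to a lower semicontinuous, geodesically convex function $\mathcal E^1\to(-\infty,\infty]$, bounded below on bounded sets. The sets $\{M\le C,\ d_1(0,\cdot)\le C\}$ are compact.

**(F4) Slope inequality** [BB; BDL2, Lemma 3.3]. Let $\chi$ be a Kähler form or zero. If $u_t$ is the geodesic from $\varphi\in\mathcal H$ to $w\in\mathcal E^1$, then
$$(M+\mathcal J_\chi)(w)-(M+\mathcal J_\chi)(\varphi)\ge-\int\big(S_\varphi-\bar S-\operatorname{tr}_\varphi\chi+\bar\chi\big)\dot u_0\,dm_\varphi .$$

**(F5) Energy bounds** [DR, CC]. On $\mathcal H\cap\{E=0\}$, each $\mathcal J_\eta$ is bounded on $d_1$-bounded sets, and $\mathcal J_\omega\ge C^{-1}d_1(0,\cdot)-C$. (The functional $\mathcal J_\omega$ is Aubin's $I-J$.)

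**(F6) The Chen–Cheng estimate** ([CC]; §3 of arXiv:1801.00656). Suppose $\varphi\in\mathcal H$ and $F=\log(m_\varphi/m)$ satisfy $\Delta_\varphi F=\operatorname{tr}_\varphi\eta-g$. If $\eta$ lies in a $C^\infty$-bounded set, and $\sup|g|$ and $\operatorname{Ent}(\varphi)$ are bounded, then $F$ is bounded in $W^{2,p}$ for every $p<\infty$.

**(F7) The Calabi–Yau theorem** (in the form of Chen–He [CH]). If $F\in W^{1,p}$, $p>2n$ and $\int e^Fdm=1$, then $m_\varphi=e^Fm$ has a solution $\varphi\in W^{3,p}$ with $\omega_\varphi>0$. It is unique modulo constants, and its norm is bounded in terms of $\|F\|_{W^{1,p}}$.

**(F8) Rearrangements.** One has $\|u^*-v^*\|_p\le\|u-v\|_p$ and $\int uv\le\langle u^*,v^*\rangle$. Every $v\in L^1(m)$ equals $v^*\circ\tau$ for some measure-preserving $\tau:X\to(0,1)$ [R]. If $u^*=v^*$, then $v$ lies in the $L^1$ closure of $\{u\circ\sigma:\sigma\in G\}$. The last statement is Katok's lemma, in the form [L1, Lemma 3.2].

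The set $\mathcal R$ consists of the geodesic rays $\ell:[0,\infty)\to\mathcal E^1$ with $\ell_0=0$, $E(\ell_t)=0$ and $d_1(0,\ell_t)=t$. The slope is $M^\infty(\ell)=\lim_{t\to\infty}M(\ell_t)/t$.

## 3. Rearrangements and rays

For $k,h\in\mathfrak g$, write $k\prec h$ if $\langle k^*,\lambda\rangle\le\langle h^*,\lambda\rangle$ for every nonincreasing $\lambda\in L^1(0,1)$. It suffices to test $\lambda$ of mean zero. The next lemma is essentially classical; compare [BFR].

**Lemma 1.**

(a) *For $h\in\mathfrak g$ and $v\in L^1(m)$, we have $\sup_{\sigma\in G}\int(h\circ\sigma)v\,dm=\langle h^*,v^*\rangle$. In particular, $h\mapsto\langle h^*,\lambda\rangle$ is convex for nonincreasing $\lambda$.*

(b) *If $k\prec h$, there are $\sigma_j\in G$ with $h\circ\sigma_j\rightharpoonup k$ weakly in $L^2$.*

(c) *For $0\ne f\in\mathfrak t_+$ there is $c_f>0$ such that $\langle f,\lambda\rangle\ge c_f\|\lambda\|_1$ for every nonincreasing $\lambda\in L^1$ of mean zero.*

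*Proof.* (a) The inequality $\le$ is in (F8). Write $v=v^*\circ\tau$. By Katok's lemma, $h^*\circ\tau$ is an $L^1$ limit of functions $h\circ\sigma_j$. These are uniformly bounded, so $\int(h\circ\sigma_j)v\,dm\to\langle h^*,v^*\rangle$.

(b) Let $Z$ be the weak closure in $L^2$ of the orbit of $h$. It is bounded, hence weakly metrizable, and it contains every function equidistributed with $h$.

We claim that $Z$ is convex. Take $h_1,h_2$ in the orbit and measurable sets $A_j$ with $1_{A_j}\rightharpoonup\frac12$. Then
$$k_j=1_{A_j}h_1+(1-1_{A_j})h_2\rightharpoonup\tfrac12(h_1+h_2).$$
Also $\int\theta(k_j)\,dm\to\int\theta(h)\,dm$ for every continuous $\theta$. The $k_j$ are uniformly bounded, so $k_j^*\to h^*$ in $L^2$. Writing $k_j=k_j^*\circ\tau_j$, we get $h^*\circ\tau_j\rightharpoonup\frac12(h_1+h_2)$. Hence this midpoint lies in $Z$. Passing to weak limits, $Z$ is midpoint convex. Being closed, it is convex.

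If $k\prec h$, then (a) gives $\int kv\,dm\le\sup_{z\in Z}\int zv\,dm$ for all $v\in L^2$. By Hahn–Banach, $k\in Z$.

(c) The function $\Gamma(s)=\int_0^sf$ is concave, vanishes at $0$ and $1$, and is not identically zero. Thus $\Gamma(s)\ge c\,s(1-s)$ for some $c>0$. Integration by parts gives
$$\langle f,\lambda\rangle=\int\Gamma\,d(-\lambda)\ge c\int s(1-s)\,d(-\lambda)=\frac c2\iint|\lambda(s)-\lambda(t)|\,ds\,dt\ge\frac c2\|\lambda\|_1.\qquad\blacksquare$$

For $\varphi\in\mathcal H$ and $w\in\mathcal E^1$, let $u_t$, $0\le t\le1$, be the geodesic from $\varphi$ to $w$. Its initial velocity is $\dot u_0=\inf_{t>0}(u_t-\varphi)/t$. Let $\lambda(\varphi,w)$ be the rearrangement of $\dot u_0$ with respect to $m_\varphi$.

**Lemma 2.** *The function $\lambda(\varphi,w)$ has mean $E(w)-E(\varphi)$ and $L^1$ norm $d_1(\varphi,w)$. It satisfies $\lambda(\varphi,u_t)=t\lambda(\varphi,w)$ and*
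$$\|\lambda(\varphi,w)-\lambda(\varphi',w')\|_1\le C\big(d_1(\varphi,\varphi')+d_1(w,w')\big).$$

*Proof.* The scaling identity holds because subsegments of geodesics are geodesics.

Suppose first that $w,w'\in\mathcal H$. The mean and norm are given by (F2). Choose a regularized maximum $z\in\mathcal H$ with $\max(w,w')\le z\le\max(w,w')+\varepsilon$. Monotonicity of geodesics gives $\lambda(\varphi,w)\le\lambda(\varphi,z)$. Hence
$$\|\lambda(\varphi,z)-\lambda(\varphi,w)\|_1=E(z)-E(w)\le\int(z-w)\,dm_w\le Cd_1(w,w')+\varepsilon .$$
The same holds for $w'$. This proves the estimate in the second variable. By (F2), $\lambda(\varphi,w)(s)=-\lambda(w,\varphi)(1-s)$ almost everywhere, which gives the estimate in the first variable.

For general $w$, choose $w^j\in\mathcal H$ decreasing to $w$. The geodesics decrease to $u_t$. Since infima commute, their initial velocities decrease to $\dot u_0$. The means are bounded below, so the convergence holds in $L^1(m_\varphi)$. All the assertions pass to the limit. $\blacksquare$

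For $\ell\in\mathcal R$ we therefore have $\lambda(0,\ell_t)=t\lambda_\ell$, $\int\lambda_\ell=0$ and $\|\lambda_\ell\|_1=1$. In particular,
$$|\langle f-f',\lambda_\ell\rangle|\le\|f-f'\|_\infty.\tag{1}$$

**Lemma 3.** *For every $J\in\mathcal O$, we have $\mu(J)^*\in\overline P$.*

*Proof.* Let $\varphi$ correspond to $J$, and put $f=\mu(J)^*$. By (F4), (F8) and Lemma 2,
$$M(\ell_t)-M(\varphi)\ge-\langle f,\lambda(\varphi,\ell_t)\rangle\ge-t\langle f,\lambda_\ell\rangle-C\|f\|_\infty d_1(0,\varphi).$$
Divide by $t$ and let $t\to\infty$. $\blacksquare$

The next lemma adapts the usual extraction of a destabilizing ray, as in [CC].

**Lemma 4.** *Let $Q\subset\mathfrak t_+$ be nonempty. Suppose that for each $\ell\in\mathcal R$ some $f\in Q$ has $W_\ell(f)>0$. Put*
$$M_N(u)=M(u)+\sup\{\langle f,\lambda(0,u)\rangle:f\in Q,\ \|f\|_\infty\le N\}.$$
*Then there are $N,\delta,C>0$ such that $M_N\ge\delta\,d_1(0,\cdot)-C$ on $\mathcal E^1\cap\{E=0\}$.*

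*Proof.* Fix $f_0\in Q$ and consider only $N\ge\|f_0\|_\infty$. Each $M_N$ vanishes at $0$, is bounded below on bounded sets, and is convex along geodesics issuing from $0$.

If the conclusion fails, then for each large integer $j$ there is $u^j$ with
$$E(u^j)=0,\qquad T_j=d_1(0,u^j)\ge j,\qquad M_j(u^j)\le T_j/j.$$
Let $u^j_t$, $0\le t\le T_j$, be the unit-speed geodesic from $0$ to $u^j$. By convexity, $M_j(u^j_t)\le t/j$. In particular, $M(u^j_t)\le(1+\|f_0\|_\infty)t$.

By (F3) and Arzelà–Ascoli, a subsequence of these geodesics converges locally uniformly. By (F1), the limit is a ray $\ell\in\mathcal R$. For fixed $f\in Q$ and large $j$,
$$M(u^j_t)+\langle f,\lambda(0,u^j_t)\rangle\le t/j.$$
Lower semicontinuity and Lemma 2 give $M(\ell_t)+t\langle f,\lambda_\ell\rangle\le0$. Thus $W_\ell(f)\le0$ for all $f\in Q$, a contradiction. $\blacksquare$

Taking $Q=\{f\}$ gives
$$f\in P\quad\Longrightarrow\quad\inf_{\ell\in\mathcal R}W_\ell(f)>0.\tag{2}$$
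By (1) and (2), $P$ is open in $\mathfrak t_+$ and $\overline P$ is closed. If $f\in\overline P$ and $\varepsilon>0$, then $s\mapsto f(s)+\varepsilon(\frac12-s)$ lies in $P$ by Lemma 1(c). So $\overline P$ is the closure of $P$.

## 4. A fixed point formulation

In §§4–6, fix $\alpha=\frac12$ and $p>4n$. Let $B=C^{1,\alpha}(X)/\mathbb R$, identified when convenient with the functions of $m$-mean zero. The inclusion $W^{2,p}/\mathbb R\subset B$ is compact.

For $F\in B$, let $\varphi=\varphi_F$ be the solution of
$$m_\varphi=\frac{e^Fm}{\int e^Fdm},\qquad E(\varphi)=0.$$
By (F7) and Schauder estimates, $\varphi_F\in C^{3,\alpha}$. On bounded subsets of $B$, it is bounded in $C^{3,\alpha}$ and $\omega_\varphi$ is uniformly positive. By the inverse function theorem, $F\mapsto\varphi_F$ is a smooth map $B\to C^{3,\alpha}$.

Let $\Phi_F$ be the time-one map of the Moser vector field $Y_t$, defined by
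$$\iota_{Y_t}\omega_{t\varphi}=\tfrac i2(\partial\varphi-\bar\partial\varphi),$$
and let $\Psi_F=\Phi_F^{-1}$. These are $C^1$ diffeomorphisms. They depend continuously on $F$ in the $C^1$ topology and are uniformly Lipschitz for $F$ in a bounded set. They are $C^r$ when $\varphi$ is $C^{r+2}$. Moser's identity $\Phi_F^*\omega_\varphi=\omega$ holds for smooth $\varphi$, and in general by approximating $\varphi$ in $C^3$.

For $k\in\mathfrak g$, define
$$T_k(F)=\Delta_\varphi^{-1}\big(\operatorname{tr}_\varphi\operatorname{Ric}\omega-\bar S-k\circ\Psi_F\big)\in W^{2,p}/\mathbb R,\qquad\varphi=\varphi_F.$$
The function in parentheses is continuous and has $m_\varphi$-mean zero, so $T_k(F)$ is well defined. By the $W^{2,p}$ estimate for $\Delta_\varphi$, the map
$$(\mathfrak g,\|\cdot\|_\infty)\times B\to B,\qquad(k,F)\mapsto T_k(F),$$
is continuous and sends bounded sets to relatively compact sets.

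**Lemma 5.** *Suppose $F\in W^{2,p}$ satisfies $\Delta_\varphi F=\operatorname{tr}_\varphi\eta-g\circ\Psi_F$, where $\varphi=\varphi_F$ and $\eta,g$ are smooth. Then $F$, $\varphi$ and $\Phi_F$ are smooth. In particular, if $F=T_k(F)$, then $J=\Phi_F^*J_0$ lies in $\mathcal O$ and $\mu(J)=k$.*

*Proof.* Suppose $\varphi\in C^{r+2,\alpha}$ with $r\ge1$. Then $\Psi_F\in C^r$, so the right side is in $C^{r-1,\alpha}$. Schauder theory gives $F\in C^{r+1,\alpha}$, and then $\varphi\in C^{r+3,\alpha}$. Smoothness follows by induction. The last assertion follows from
$$S_\varphi=\operatorname{tr}_\varphi\operatorname{Ric}\omega-\Delta_\varphi F.\tag{3}$$
$\blacksquare$

## 5. Proof of Theorem C

### The terminal velocity

Let $\mathcal H^2\subset C^2(X)$ be the open convex set of $\varphi$ with $\omega_\varphi>0$. For $\varphi\in\mathcal H^2$, let $u^\varphi_t$ be the geodesic from $0$ to $\varphi$. Its terminal velocity is
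$$v_\varphi=\sup_{0\le t<1}\frac{\varphi-u^\varphi_t}{1-t}.$$

**Lemma 6.** *The map $\varphi\mapsto v_\varphi$ is continuous from $\mathcal H^2$ to $C^0(X)$.*

*Proof.* The curve $\varphi-(1-t)\max\varphi$ is a subgeodesic lying below the boundary data, so $v_\varphi\le\max\varphi$. Taking $t=0$ gives $v_\varphi\ge\varphi$. Thus $|v_\varphi|\le\|\varphi\|_\infty$.

Convex combinations of subgeodesics are subgeodesics, so $\varphi\mapsto u_t^\varphi(x)$ is concave. Hence $\varphi\mapsto v_\varphi(x)$ is convex for each $x$.

A convex function that is bounded on a ball is Lipschitz on the concentric ball of half the radius, with constant depending only on the bound and the radius. So $\varphi\mapsto v_\varphi$ is locally Lipschitz from $\mathcal H^2$ to the bounded functions with the sup norm. Finally, $v_\varphi$ is continuous on $X$ for smooth $\varphi$ by (F2), and hence for all $\varphi\in\mathcal H^2$ by density. $\blacksquare$

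It follows that $w_F=v_{\varphi_F}\circ\Phi_F\in C^0(X)$ depends continuously on $F\in B$. If $\varphi_F$ is smooth, (F2) gives $w_F^*=\lambda(0,\varphi_F)$.

### A continuous selection

Assume that alternative (2) of Theorem C fails. We must show that $K$ meets $\mu(\mathcal O)$.

Apply Lemma 4 to $Q=\{k^*:k\in K\}$, and let $N$ be the resulting constant. The set $K_N=\{k\in K:\|k\|_\infty\le N\}$ is nonempty, convex and invariant. By Lemma 1(a), its support function is
$$H(w):=\sup_{k\in K_N}\int kw\,dm=\sup_{k\in K_N}\langle k^*,w^*\rangle .$$
This function is Lipschitz on $C^0(X)$. So the sets
$$U_k=\Big\{w\in C^0(X):\int kw\,dm>H(w)-1\Big\},\qquad k\in K_N,$$
form an open cover of $C^0(X)$. Choose a locally finite partition of unity $(\theta_i)$ with $\operatorname{supp}\theta_i\subset U_{k_i}$, and set $\kappa(w)=\sum_i\theta_i(w)k_i$. Then $\kappa:C^0(X)\to K_N$ is continuous for the sup norm, and
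$$\int\kappa(w)\,w\,dm\ge H(w)-1.\tag{4}$$

### The homotopy

Choose $A>0$ such that $\chi=\operatorname{Ric}\omega+A\omega$ is positive. Define
$$\Theta_s(F)=\begin{cases}(1+s)A\varphi_F,&-1\le s\le0,\\[2pt] s\,T_{\kappa(w_F)}(F)+(1-s)A\varphi_F,&0\le s\le1.\end{cases}$$
This map $[-1,1]\times B\to B$ is continuous, sends bounded sets to relatively compact sets, and has $\Theta_{-1}=0$. We show that its fixed points are bounded uniformly in $s$.

Suppose $F=\Theta_s(F)$ with $s\le0$. Then $m_\varphi=e^{a\varphi+c}m$ for constants $a\ge0$ and $c$. Evaluating at a maximum and at a minimum of $\varphi$ gives $a\max\varphi+c\le0\le a\min\varphi+c$. Hence $F=0$ in $B$.

Now suppose $F=\Theta_s(F)$ with $0<s\le1$, and write $k=\kappa(w_F)$. This is a smooth function with $|k|\le N$. Since $\Delta_\varphi\varphi=n-\operatorname{tr}_\varphi\omega$,
$$\Delta_\varphi F=\operatorname{tr}_\varphi\big(s\operatorname{Ric}\omega-(1-s)A\omega\big)-s(\bar S+k\circ\Psi_F)+(1-s)An.\tag{5}$$
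By Lemma 5, $\varphi$ is smooth. By (3), equation (5) is equivalent to
$$S_\varphi-\bar S-(1-s)(\operatorname{tr}_\varphi\chi-\bar\chi)=s\,k\circ\Psi_F .$$

Apply (F4), with the form $(1-s)\chi$, to the geodesic from $\varphi$ to $0$. Its initial velocity is $-v_\varphi$. Using (4), we get
$$M(\varphi)+(1-s)\mathcal J_\chi(\varphi)\le-s\int(k\circ\Psi_F)\,v_\varphi\,dm_\varphi=-s\int k\,w_F\,dm\le-sH(w_F)+1.$$
Now $M(\varphi)+H(w_F)=M_N(\varphi)$ and $M+\mathcal J_\chi=\operatorname{Ent}+A\mathcal J_\omega$. So the inequality says
$$s\,M_N(\varphi)+(1-s)\big(\operatorname{Ent}(\varphi)+A\mathcal J_\omega(\varphi)\big)\le1.\tag{6}$$

By Lemma 4 and (F5), both $M_N$ and $\operatorname{Ent}+A\mathcal J_\omega$ are at least $\delta' d_1(0,\cdot)-C'$ for some $\delta'>0$. Thus (6) bounds $d_1(0,\varphi)$ independently of $s$.

The left side of (6) equals
$$\operatorname{Ent}(\varphi)-s\mathcal J_{\operatorname{Ric}\omega}(\varphi)+sH(w_F)+(1-s)A\mathcal J_\omega(\varphi).$$
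The last three terms are bounded, by (F5) and the inequality $|H(w_F)|\le Nd_1(0,\varphi)$. Hence $\operatorname{Ent}(\varphi)$ is bounded. Applying (F6) to (5) bounds $F$ in $W^{2,p}/\mathbb R$, and so in $B$.

By the Leray–Schauder theorem [GT, Theorem 11.6], $\Theta_1$ has a fixed point $F$. By Lemma 5, $\kappa(w_F)\in K\cap\mu(\mathcal O)$. So alternative (1) holds.

### Exclusivity

Suppose $K$ is open, $k\in K\cap\mu(\mathcal O)$ and $\ell\in\mathcal R$. Choose $\varepsilon>0$ such that $K$ contains the $\varepsilon$-ball about $k$. By invariance, it contains the $\varepsilon$-ball about each $k\circ\sigma$.

Since $\dot\ell_0$ is not constant, there is $g\in\mathfrak g$ with $\|g\|_\infty<\varepsilon$ and $\int g\dot\ell_0\,dm>0$. Testing with $k'=k\circ\sigma+g$ and using Lemmas 1(a) and 3,
$$\sup_{k'\in K}W_\ell(k'^*)\ge W_\ell(k^*)+\int g\,\dot\ell_0\,dm>0.$$
So alternative (2) fails. $\blacksquare$

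## 6. Proof of Theorem B

Take $(X,J,\omega)$ as the reference Kähler structure in §4. This changes neither $\mathcal O$ nor $\mu$. Put $h=\mu(J)$, so that $T_h(0)=0$.

**Step 1: linearization.** For $F\in B$ of mean zero, let $u$ be the mean-zero solution of $\Delta u=F$. As $F\to0$, we have $\varphi_F=u+O(\|F\|^2)$ in $C^{3,\alpha}$. The Moser field is $O(\|F\|)$ in $C^1$, and
$$Y_t=-\tfrac12\big(g^{j\bar k}u_{\bar k}\,\partial_j+\text{conjugate}\big)+O(\|F\|^2).$$
The map $\Psi_F$ is the time-one map of $-Y_{1-t}$. Therefore, uniformly on $X$,
$$h\circ\Psi_F=h+\operatorname{Re}(g^{j\bar k}h_ju_{\bar k})+O(\|F\|^2),$$
$$\operatorname{tr}_\varphi\operatorname{Ric}\omega-\bar S=h-\langle\operatorname{Ric}\omega,i\partial\bar\partial u\rangle+O(\|F\|^2).$$
It follows that $T_h(F)=O(\|F\|)$ in $W^{2,p}$, and hence $(\Delta_\varphi-\Delta)T_h(F)=O(\|F\|^2)$ in $L^p$. Consequently
$$T_h(F)=\Lambda F+O(\|F\|^2)\quad\text{in }B,\tag{7}$$
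where $\Lambda$ is the compact linear operator on $B$ determined by
$$\Delta(\Lambda F)=-\langle\operatorname{Ric}\omega,i\partial\bar\partial u\rangle-\operatorname{Re}(g^{j\bar k}h_ju_{\bar k}).$$

Suppose $F=\Lambda F$. Then $u$ is smooth by elliptic regularity. Since $dh=dS$,
$$\Delta^2u+\langle\operatorname{Ric}\omega,i\partial\bar\partial u\rangle+\operatorname{Re}(g^{j\bar k}S_ju_{\bar k})=0.$$
By Lichnerowicz's formula [Sz, Chapter 4], the left side is $\operatorname{Re}\mathcal D^*\mathcal Du$, where $\mathcal Du=\bar\partial\nabla^{1,0}u$. Pairing with the real function $u$ gives $\mathcal Du=0$. Thus the Hamiltonian vector field of $u$ preserves $J$. As $J$ is regular, $u=0$. By the Fredholm alternative, $I-\Lambda$ is invertible.

**Step 2: weak convergence of $h_j$ gives uniform convergence of $T_{h_j}$.** We claim that
$$\varepsilon_j:=\sup_{\|F\|\le1}\|T_{h_j}(F)-T_h(F)\|_B\longrightarrow0.$$
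Let $z$ be the mean-zero representative of $T_{h_j}(F)-T_h(F)$. It satisfies $\Delta_\varphi z=-(h_j-h)\circ\Psi_F$. So $z$ is bounded in $W^{2,p}$, uniformly in $j$ and $F$. Since $\Phi_F^*m_\varphi=m$,
$$\int|\partial z|_\varphi^2\,dm_\varphi=\int(z\circ\Phi_F)(h_j-h)\,dm .$$
The functions $z\circ\Phi_F$ are uniformly bounded and uniformly Lipschitz, so they lie in a fixed compact subset of $L^2(m)$. Weak convergence is uniform on compact sets of test functions. Hence $z\to0$ in $W^{1,2}$, uniformly in $F$. The $W^{2,p}$ bound and the compactness of $W^{2,p}\subset C^{1,\alpha}$ now prove the claim.

**Step 3: a fixed point.** Put
$$R_j(F)=(I-\Lambda)^{-1}\big(T_{h_j}(F)-\Lambda F\big).$$
This map is continuous and compact. By (7), $\|R_j(F)\|\le C(\|F\|^2+\varepsilon_j)$ near $0$, with $C$ independent of $j$. For large $j$, it therefore maps the closed ball of radius $2C\varepsilon_j$ into itself. Schauder's fixed point theorem gives fixed points $F_j\to0$, and these satisfy $F_j=T_{h_j}(F_j)$.

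By Lemma 5, $J_j=\Phi_{F_j}^*J$ lies in $\mathcal O$ and $\mu(J_j)=h_j$. Since $\Phi_{F_j}\to\mathrm{id}$ in $C^1$, we have $J_j\to J$ uniformly.

**Step 4: $J_j$ is regular for large $j$.** Let $\mathfrak h$ be the finite-dimensional space of real vector fields preserving $J$. If infinitely many $J_j$ are not regular, there are unit vectors $Z_j\in\mathfrak h$ such that $\iota_{Z_j}\omega_{\varphi_{F_j}}$ is exact. A subsequence converges to some $Z\ne0$. The form $\iota_Z\omega$ is a uniform limit of exact forms, so its integral over every loop vanishes. Hence it is exact, contradicting the regularity of $J$. $\blacksquare$

## 7. Proof of Theorem A

**Lemma 7.** *$\mathcal O^{\rm reg}$ is dense in $\mathcal O$ in the $C^\infty$ topology.*

*Proof.* Take a given $J\in\mathcal O$ as the reference structure. Let $\mathfrak h$ be as above and $d=\dim\mathfrak h$; we may assume $d>0$. By Moser's construction, it suffices to find arbitrarily small $\psi$ such that no nonzero $Z\in\mathfrak h$ preserves $\omega_\psi$.

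For $Z\ne0$, the linear map $\psi\mapsto L_Z\,i\partial\bar\partial\psi=i\partial\bar\partial(Z\psi)$ has infinite rank. Indeed, $Z\psi$ can have any germ at a point where $Z\ne0$. By compactness of the unit sphere of $\mathfrak h$, there is a finite-dimensional space $V\subset C^\infty(X)$ on which all these maps have rank at least $d$. The real algebraic set
$$\{(Z,\psi)\in\mathfrak h\times V:\ |Z|=1,\ L_Z\omega_\psi=0\}$$
then has dimension at most $(d-1)+(\dim V-d)<\dim V$. Its projection to $V$ has empty interior, which gives the required $\psi$. $\blacksquare$

The inclusion $\mu(\mathcal O)\subset\{h:h^*\in\overline P\}$ and the topological statements about $P$ were proved in §3. We now prove the main identity. Fix $h\in\mathfrak g$ and put $f=h^*$.

**Sufficiency for $h\ne0$.** Suppose $f\in P$. Since $P$ is open, $(1-\varepsilon)f\in P$ for some $\varepsilon\in(0,1)$. The set
$$K=\{k\in\mathfrak g:k\prec(1-\varepsilon)h\}$$
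is invariant, and it is convex by Lemma 1(a). It contains $(1-\varepsilon)h$, so alternative (2) of Theorem C fails. Hence there is $J'\in\mathcal O$ with $\mu(J')\prec(1-\varepsilon)h$.

By Lemma 7, choose a regular $J$ with $\|\mu(J)-\mu(J')\|_\infty\le\varepsilon c_f$. For nonincreasing $\lambda$ of mean zero, Lemma 1(c) gives
$$\langle\mu(J)^*,\lambda\rangle\le(1-\varepsilon)\langle f,\lambda\rangle+\varepsilon c_f\|\lambda\|_1\le\langle f,\lambda\rangle .$$
Thus $\mu(J)\prec h$. By Lemma 1(b), there are $\sigma_j\in G$ with $h\circ\sigma_j\rightharpoonup\mu(J)$. These functions are uniformly bounded. By Theorem B, $h\circ\sigma_j\in\mu(\mathcal O^{\rm reg})$ for large $j$. By invariance, $h\in\mu(\mathcal O^{\rm reg})$.

**Necessity for $h\ne0$.** Suppose $h\in\mu(\mathcal O^{\rm reg})$. By Theorem B, $(1-\varepsilon)h\in\mu(\mathcal O)$ for some $\varepsilon\in(0,1)$. By Lemmas 3 and 1(c), every $\ell\in\mathcal R$ satisfies
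$$W_\ell(f)=W_\ell((1-\varepsilon)f)+\varepsilon\langle f,\lambda_\ell\rangle\ge\varepsilon c_f>0.$$
So $f\in P$.

**The known case $h=0$.** If $0\in P$, Theorem C with $K=\{0\}$ gives a cscK metric. If it had a nonconstant Killing potential, the gradient flow of that potential would produce a nonconstant geodesic line of cscK potentials in $\{E=0\}$. The K-energy would be constant on this line, contradicting Lemma 4 with $Q=\{0\}$. So the metric is regular.

Conversely, suppose there is a regular cscK metric. By the Matsushima–Lichnerowicz theorem, all holomorphic vector fields are parallel for it, so $\operatorname{Aut}_0(X)$ fixes this metric. By [BDL2, Theorem 1.5], $M$ is coercive modulo $\operatorname{Aut}_0(X)$. Here this means $M\ge\delta d_1(0,\cdot)-C$ on $\{E=0\}$. Hence $0\in P$.

**The closure.** The rearrangement of a continuous function on the connected manifold $X$ is continuous on $[0,1]$. So the uniform closure of $\{\mu(J)^*\}$ lies in $\overline P\cap C[0,1]$.

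Conversely, let $f\in\overline P\cap C[0,1]$. After adding $\varepsilon(\frac12-s)$, we may assume $f\in P$. Composing a Morse function with its distribution function gives a continuous measure-preserving map $\tau:X\to[0,1]$. Choose $h\in\mathfrak g$ uniformly close to $f\circ\tau$. Then $h^*$ is uniformly close to $f$. Since $P$ is open, $h^*\in P$, and so $h\in\mu(\mathcal O)$. $\blacksquare$

## 8. Proofs of the corollaries

**Corollary 1.** If $M^\infty\ge0$, every nonzero $f\in\mathfrak t_+$ lies in $P$ by Lemma 1(c), and Theorem A applies. Conversely, if the image contains arbitrarily small functions, Lemma 3 and (1) give $0\in\overline P$. Finally, a cscK metric gives $0\in\mu(\mathcal O)$, and hence semistability by Lemma 3. $\blacksquare$

**Corollary 2.** We use three known facts.

* The non-Archimedean K-energy satisfies $M^{\rm NA}\le\operatorname{DF}$, with equality after a suitable normalized base change. A base change of degree $d$ multiplies both $M^{\rm NA}$ and $\lambda_{\mathcal X}$ by $d$ [BHJ].
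* Each $\mathcal X$ determines a geodesic ray $\ell^{\mathcal X}$ from $0$. Its K-energy slope is $M^{\rm NA}(\mathcal X)$ [BJ, Theorem C], and its initial velocity has the Duistermaat–Heckman distribution [H1].
* If $M^\infty(\ell)<\infty$, there are $\mathcal X_j$ with $M^{\rm NA}(\mathcal X_j)\to M^\infty(\ell)$ and $\lim_{t\to\infty}d_1(\ell^{\mathcal X_j}_t,\ell_t)/t\to0$. This combines [Li], [BJ, Theorem C] and Trusiani's proof of the regularization conjecture [T, Corollary A].

By the first fact, we may replace $\operatorname{DF}$ by $M^{\rm NA}$ in the statement. We claim that, for $f\in\mathfrak t_+$ and $\delta\ge0$,
$$W_\ell(f)\ge\delta\ \ \forall\ell\in\mathcal R\quad\Longleftrightarrow\quad M^{\rm NA}(\mathcal X)+\langle f,\lambda_{\mathcal X}\rangle\ge\delta\|\lambda_{\mathcal X}\|_1\ \ \forall\mathcal X .$$

For the forward implication, normalize $\ell^{\mathcal X}$ by subtracting a linear function of $t$ and rescaling time. If $\lambda_{\mathcal X}=0$, the ray consists of constants and the inequality reads $0\ge0$.

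For the converse, we may assume $M^\infty(\ell)<\infty$ and take $\mathcal X_j$ as in the third fact. The function $t\mapsto d_1(\ell_t^{\mathcal X_j},\ell_t)$ is convex [BDL1] and vanishes at $0$. Hence $d_1(\ell_1^{\mathcal X_j},\ell_1)\to0$. By Lemma 2, $\lambda_{\mathcal X_j}\to\lambda_\ell$ in $L^1$, and the inequality passes to the limit.

The claim with $\delta>0$, together with (2) and Theorem A, gives the first assertion. The claim with $f=0$ and $\delta=0$, together with Corollary 1, gives the second. $\blacksquare$

**Corollary 3.** The inequality $\ge$ follows from Lemma 3 and Hölder's inequality. Suppose the infimum is $c>0$. The convex invariant set $K=\{k\in\mathfrak g:\|k\|_p<c\}$ misses $\mu(\mathcal O)$. By Theorem C and duality, there is $\ell\in\mathcal R$ with
$$0\ge M^\infty(\ell)+\sup_{k\in K}\int k\,\dot\ell_0\,dm=M^\infty(\ell)+c\|\ell\|_q .$$
Since $M^\infty(\ell)>-\infty$ and $\lambda_\ell$ is not constant, $0<\|\ell\|_q<\infty$. This ray gives equality. $\blacksquare$

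**Corollary 4.** Apply Theorem C to the following open convex invariant subsets of $\mathfrak g$:
$$\{a<k<b\},\qquad\{k<-\bar S\},\qquad\{k>-\bar S\}.$$
Each is nonempty under the corresponding hypothesis. For $v\in L^1(m)$ of mean zero, their support functions $\sup_k\int kv\,dm$ are, respectively,
$$\langle f_{a,b},v^*\rangle,\qquad\bar S\inf v^*,\qquad\bar S\sup v^*,$$
where $f_{a,b}\in\mathfrak t_+$ takes only the values $b$ and $a$. The first is approached by taking $k$ close to $b$ where $v$ is largest and close to $a$ elsewhere. For the other two, $(k+\bar S)/\bar S$ ranges over all smooth positive probability densities. Taking $v=\dot\ell_0$ and using Lemma 1(a) gives the three criteria. $\blacksquare$
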